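\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bN}{\mathbf N}
\newcommand{\half}{\tfrac12}
\newcommand{\chibar}{\overline{\chi}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A fifth moment of Dirichlet L-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Assuming the Riemann hypothesis for Dirichlet L-functions, we evaluate the mean of $L(\half,\chi)^3L(\half,\chibar)^2$ over the characters to a single modulus $q$, for almost every prime $q$.
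\end{abstract}
\maketitle

\section{Introduction}
Asymptotic formulas for the even moments of the Riemann zeta function stop at the fourth, which was found by Ingham \cite{I} and refined by Heath-Brown \cite{HB1}. For the Dirichlet L-functions to one modulus, the leading term of the fourth moment is due to Heath-Brown \cite{HB2} and Soundararajan \cite{S1}. Young \cite{Y} showed that for prime $q$,
\begin{equation}\label{eq:young}
\frac1{q-2}\sum_{\chi\ne\chi_0}|L(\half,\chi)|^4=P_4(\log q)+O(q^{-5/512+\varepsilon}),
\end{equation}
where $P_4$ is the polynomial predicted in \cite{CFKRS}. Since then the exponent has been improved \cite{BFKMM}, general moduli have been treated \cite{Wu}, and the analog for twists of a cusp form has been proved \cite{KMS,BP}. All of these moments have degree four.

The asymptotic formulas of higher degree in the literature involve a smooth sum over the modulus. The sixth and eighth moments are known with such a sum and a short integration in $t$ \cite{CIS,CLMR8}. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR6} removed the integration from the sixth moment; see also \cite{CL} for a related mixed moment. These proofs replace $q$ by a complementary divisor. They need $q$ to run smoothly over the integers, and they do not determine the moment for individual moduli.

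Here we pass beyond degree four for individual prime moduli, at the central point. Put
\begin{equation*}
\cM(q)=\frac1{q-1}\sum_{\chi\ne\chi_0}L(\half,\chi)^3L(\half,\chibar)^2 .
\end{equation*}
\begin{theorem}\label{thm:main}
Assume the generalized Riemann hypothesis (GRH) for Dirichlet L-functions, and fix $A,\varepsilon>0$. For all but $O(Q(\log Q)^{-A})$ primes $q\in(Q,2Q]$ we have
\begin{equation}\label{eq:main}
\cM(q)=P(\log q)+O\big((\log q)^{9/4+\varepsilon}\big).
\end{equation}
Here $P$ is the polynomial of degree six predicted by the recipe of \cite{CFKRS}. Its leading coefficient is
\begin{equation*}
\frac1{144}\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big).
\end{equation*}
\end{theorem}
Thus the first four terms of the prediction are confirmed. A proof of GRH for Dirichlet L-functions has recently been announced; see \cite{AC,Liu}. We have not checked it, so we keep GRH as a hypothesis. No other L-functions enter the argument. The usual consequence of GRH is the bound $O((\log q)^{25/4})$ for the fifth absolute moment \cite{S2,Sz}, and this exceeds the main term in \eqref{eq:main}.

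To describe the problem, split each of the five L-functions into dyadic sums, of lengths $N_1\ge\dots\ge N_5$. Averaging over $\chi$ leads to
\begin{equation}\label{eq:model}
\frac1q\sum_{n_1\asymp N_1}\cdots\sum_{n_5\asymp N_5}\frac{S(-n_1\cdots n_5,1;q)}{\sqrt{n_1\cdots n_5}} .
\end{equation}
The main terms come from $N_1\cdots N_5\approx q^2$. An integration in $t$ would confine us to that range. At the central point every range must be treated, which was also the chief obstacle in \cite{Y}.

We use two methods. When $N_3N_4N_5$ is below $q^2$, we apply Poisson summation in $n_1$ and then reciprocity, after which $q$ appears as the argument of characters to other moduli. The large sieve allows $q$ to carry arbitrary weights. When $N_3N_4N_5$ is above $q^2$, we dualize all five variables and obtain a bilinear form in hyper-Kloosterman sums. Its variables can be as long as $q^{2/3}$ and $q(\log q)^{-C}$. At such lengths the estimates of \cite{KMS,FKMS} do not improve on orthogonality, and orthogonality gives no saving. We take the trace of a high power of the associated matrix, and we show that a large value of the form would force many large eigenvalues.

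The two methods meet at $N_1=\dots=N_5=q^{2/3}$. Each is effective to within a power of $\log q$ of this point, so only $O((\log\log q)^5)$ dyadic boxes are left over. They account for the error term in \eqref{eq:main}.

Theorem \ref{thm:main} falls short of a full analog of \eqref{eq:young}, since it has an exceptional set and no power saving. We also do not reach the sixth moment. There the same two methods fail to meet: they miss six variables of a common length between $q^{1/2}$ and $q^{2/3}$.

\subsection{Sources of the methods}
The division of the problem by relative lengths follows \cite{Y}. Reciprocity after Poisson summation is familiar from twisted second moments \cite{BCH,C}. Playing a trace against a multiplicity is the idea of Sarnak and Xue \cite{SX}, as developed by Bourgain and Gamburd \cite{BG}. Our multiplicities come from dilations, in the spirit of the amplification in \cite{DFI}. Shkredov \cite{Sh} and Pascadi \cite{Pa} have bounded matrices of classical Kloosterman sums by means of words in $SL_2$. For hyper-Kloosterman sums we use words in a free product, whose traces are estimated by \cite{AS,DL}.

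\section{Notation and background}
\subsection{Dirichlet L-functions}
Throughout, $Q$ is large and $q$ is a prime in $(Q,2Q]$. A sum over $q$ runs over these primes. Write $\E=(q-1)^{-1}\sum_{\chi\ne\chi_0}$, and let $\tau(\chi)$ be the Gauss sum. For $\chi\neq\chi_0$,
\begin{equation*}
L(\half,\chi)=\epsilon(\chi)L(\half,\chibar),\qquad
\epsilon(\chi)^2=\frac{\chi(-1)\tau(\chi)^2}{q},\qquad
\tau(\chi)\tau(\chibar)=\chi(-1)q .
\end{equation*}
Hence $\cM(q)=\E\,\epsilon(\chi)^{-2}L(\half,\chi)^5$. For $q\nmid x$, orthogonality gives
\begin{equation}\label{eq:orth}
\E\,\tau(\chi)^j\chibar(x)=\sum_{u_1\cdots u_j\equiv x\ (q)}e\Big(\frac{u_1+\dots+u_j}q\Big)-\frac{(-1)^j}{q-1}.
\end{equation}

\subsection{The conjecture for the fifth moment}
Let $s=(s_1,\dots,s_5)$. For a pair $I=\{a,b\}\subset\{1,\dots,5\}$ define
\begin{equation*}
Z_I(s)=\sum_{n_an_b=\prod_{j\notin I}n_j}\ \prod_{i\in I}n_i^{-1/2+s_i}\prod_{j\notin I}n_j^{-1/2-s_j}
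=A_I(s)\prod_{i\in I,\ j\notin I}\zeta(1+s_j-s_i).
\end{equation*}
The Euler product $A_I$ converges absolutely when all $|\re s_j|<1/4$, which continues $Z_I$ to that region. Put
\begin{gather*}
G(s_a,s_b)=2(2\pi)^{s_a+s_b-1}\Gamma(\half-s_a)\Gamma(\half-s_b)\cos\big(\tfrac\pi2(s_a-s_b)\big),\\
R_I(s)=q^{-s_a-s_b}G(s_a,s_b)Z_I(s),\qquad R(s)=\sum_IR_I(s).
\end{gather*}
The function $G$ is the product of the gamma factors in two functional equations, averaged over the parity of $\chi$. The recipe of \cite{CFKRS} predicts that $\E\,\epsilon(\chi)^{-2}\prod_jL(\half+s_j,\chi)$ is close to $R(s)$.

The function $R$ is symmetric and has at most simple poles along $s_i=s_j$. It is therefore holomorphic. By Stirling's formula, and the maximum principle near $s_i=s_j$,
\begin{equation}\label{eq:Rbound}
R(s)\ll Q^\varepsilon(1+|s|)^{O(1)}\max_{a\ne b}Q^{-\re(s_a+s_b)}\qquad(|\re s_j|\le\tfrac15).
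\end{equation}
We define $P$ by $P(\log q)=R(0)$. Expanding along a generic line through the origin shows that $P$ is a polynomial of degree at most six. Its leading term is
\begin{equation*}
A_I(0)\lim_{s\to0}\sum_I\frac{q^{-s_a-s_b}}{\prod_{i\in I,j\notin I}(s_j-s_i)}
=-\frac{A_I(0)}{2(2\pi i)^2}\oint\!\!\oint\frac{q^{-z_1-z_2}(z_1-z_2)^2}{z_1^5z_2^5}\,dz_1\,dz_2 .
\end{equation*}
This equals $A_I(0)(\log q)^6/144$, and $A_I(0)=\prod_p(1-1/p)^2(1+2/p)$.

\subsection{Mean value estimates}
We use GRH through the Lindel\"of bound and through the following weak form of Szab\'o's theorem \cite[Theorem 1]{Sz}. A star restricts a sum to primitive characters.
\begin{lemma}\label{lem:szabo}
Assume GRH. Fix $n\ge1$ and $B>0$. For $c\ge3$ and real $|t_j|\le c^B$,
\begin{equation*}
\sumstar_{\psi\ (c)}\prod_{j=1}^n|L(\half+it_j,\psi)|\ll c(\log c)^{n/4+\varepsilon}\prod_{i<j}\Big(1+\min\Big(\log c,\frac1{|t_i-t_j|}\Big)\Big)^{1/2}.
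\end{equation*}
\end{lemma}
We also use the hybrid large sieve \cite{G}. For $|a_q|\le1$ and $C,T\ge1$ it gives
\begin{equation}\label{eq:LS}
\sum_{c\le C}\sumstar_{\psi\ (c)}\int_{-\infty}^\infty\Big|\sum_qa_q\psi(q)q^{it}\Big|^2\frac{dt}{(1+|t|/T)^2}\ll(C^2T+Q)Q .
\end{equation}

\subsection{Exponential sums on tori}
Let $f$ be a Laurent polynomial in $n$ variables over $\F_q$. Let $\Delta$ be the convex hull of its exponents and the origin. For a face $\sigma$ of $\Delta$, let $f_\sigma$ be the sum of the terms with exponents in $\sigma$. One calls $f$ nondegenerate if, for each face $\sigma$ not containing the origin, the $x_i\,\partial f_\sigma/\partial x_i$ have no common zero in $(\overline{\F}_q^\times)^n$. In that case, if $\dim\Delta=n$, then by \cite{AS} and \cite[Theorem 1.3]{DL},
\begin{equation}\label{eq:AS}
\Big|\sum_{x\in(\F_q^\times)^n}e(f(x)/q)\Big|\le n!\operatorname{vol}(\Delta)\,q^{n/2}.
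\end{equation}

\subsection{Conventions}
The small positive number $\varepsilon$ need not be the same at each occurrence, and $B$ is any fixed large number. We set
\begin{equation*}
\eta=10^{-3},\qquad H=(\log Q)^{4r},
\end{equation*}
where the positive integer $r$ will be chosen in terms of $A$. Implied constants may depend on $\varepsilon$, $B$ and $r$. We fix a smooth $W\ge0$, supported in $[\half,2]$, with $\sum_{\nu\in\Z}W(x/2^\nu)=1$ for $x>0$. Put
\begin{equation*}
\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx,\qquad W^\dagger(y)=\int_0^\infty W(x)x^{-1/2}e(-xy)\,dx .
\end{equation*}

\section{The structure of the fifth moment}
\subsection{Decomposition into boxes}
Let $S_N(\chi)=\sum_n\chi(n)n^{-1/2}W(n/N)$. By Poisson summation,
\begin{equation}\label{eq:poisson}
S_N(\chi)=\frac{\tau(\chi)}{\sqrt q}\sum_{k\ne0}\chibar(k)\gamma_N(k),\qquad
\gamma_N(k)=\Big(\frac Nq\Big)^{1/2}W^\dagger\Big(\frac{kN}q\Big).
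\end{equation}
In particular the terms with $N>Q^{1+\eta}$ are negligible. A \emph{box} is a tuple $\bN=(N_1,\dots,N_5)$ of powers of two with $1\le N_j\le Q^{1+\eta}$. There are $O((\log Q)^5)$ boxes, and
\begin{equation}\label{eq:decomp}
\cM(q)=\sum_{\bN}\cS(\bN)+O(Q^{-1}),\qquad
\cS(\bN)=\E\,\epsilon(\chi)^{-2}\prod_{j=1}^5S_{N_j}(\chi).
\end{equation}
The expected value of $\cS(\bN)$ is
\begin{equation*}
\cR(\bN)=\frac1{(2\pi i)^5}\int R(s)\prod_{j=1}^5\widetilde W(s_j)N_j^{s_j}\,ds,
\end{equation*}
taken over any vertical lines with $|\re s_j|\le1/5$. Both expressions are symmetric in the $N_j$. When discussing a single box we assume $N_1\ge\dots\ge N_5$, and we write
\begin{equation*}
K_j=\max(1,Q/N_j),\qquad \Lambda=N_2N_3N_4N_5,\qquad\rho=\frac1Q\Big(\frac\Lambda{N_1}\Big)^{1/2}.
\end{equation*}
Thus $K_1\le\dots\le K_5$ are the dual lengths, in the sense that
\begin{equation}\label{eq:gamma}
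\gamma_{N_j}(k)\ll K_j^{-1/2}(1+|k|/K_j)^{-B}\qquad(k\ne0).
\end{equation}

By \eqref{eq:orth} and Weil's bound, $\E\,\epsilon(\chi)^{\pm2}\chi(n)\ll q^{-1/2}$. We use this once directly, and once after applying \eqref{eq:poisson} to the first four factors. This gives
\begin{equation}\label{eq:trivial}
\cS(\bN)\ll Q^{-1/2}\min(N_1\cdots N_5,\ K_1K_2K_3K_4N_5)^{1/2}.
\end{equation}

\subsection{Overview of the proof}
Theorem \ref{thm:main} rests on four statements. The first is unconditional and holds for every $q$. It is proved in Section \ref{sec:bilinear}.
\begin{proposition}\label{prop:dual}
Suppose $K_1,\dots,K_5$ can be divided into two nonempty groups, one with product at most $Q/H$ and the other with product at most $Q^{9/10}$. Then $\cS(\bN)\ll(\log Q)^{16-r/80}$.
\end{proposition}
The second is proved in Sections \ref{sec:recip}, \ref{sec:main} and \ref{sec:error}.
\begin{proposition}\label{prop:recip}
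Assume GRH, and let $N_1\ge Q^{1/10}$. Then
\begin{equation*}
\frac1Q\sum_q|\cS(\bN)-\cR(\bN)|\ll Q^{-1/100}+\rho Q^\eta .
\end{equation*}
If $K_1\ge Q^{1/4}$, the factor $Q^\eta$ may be replaced by $(\log Q)^{10}$.
\end{proposition}
The last two are proved in Sections \ref{sec:assemble} and \ref{sec:critical}.
\begin{lemma}\label{lem:assemble}
We have $\sum_{\bN}\cR(\bN)=P(\log q)+O(Q^{-\eta/6})$. Moreover,
\begin{equation}\label{eq:Rsmall}
\cR(\bN)\ll Q^\varepsilon\min\Big(\frac{N_1\cdots N_5}{Q^2},\frac{Q^2}{N_1\cdots N_5}\Big)^{1/5}.
\end{equation}
\end{lemma}
\begin{lemma}\label{lem:critical}
On GRH, every box satisfies $\cS(\bN)\ll(\log Q)^{9/4+\varepsilon}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $r\ge80(A+21)$. Call a box good if
\begin{equation*}
\sum_q|\cS(\bN)-\cR(\bN)|\ll Q(\log Q)^{-A-5}.
\end{equation*}
If $N_1<Q^{1/10}$, the box is good by \eqref{eq:trivial} and \eqref{eq:Rsmall}. Assume $N_1\ge Q^{1/10}$. If $K_3K_4K_5\ge Q^{1.01}$, then
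\begin{equation*}
\rho^2\le\frac{N_3N_4N_5}{Q^2}\le\frac{Q^{1+3\eta}}{K_3K_4K_5}\le Q^{-7\eta},
\end{equation*}
and the box is good by Proposition \ref{prop:recip}.

Now let $K_3K_4K_5<Q^{1.01}$. Then $K_3\le Q^{0.34}$ and $N_1\cdots N_5\ge Q^{3.3}$, so $\cR(\bN)\ll Q^{-1/4}$. There are three cases.

(i) Suppose $K_4K_5>Q^{0.9}$. Then $K_3<Q^{0.11}$ and $K_4\le Q^{0.505}$, so $K_1K_2K_3K_4\le Q^{0.835}$. If $K_5>Q^{0.9}$, then $N_5<Q^{0.1}$ and \eqref{eq:trivial} applies. Otherwise Proposition \ref{prop:dual} applies, with $K_5$ alone in its group. The box is good.

(ii) Suppose $K_4K_5\le Q^{0.9}$ and $K_1K_2K_3\le Q/H$. The box is good by Proposition \ref{prop:dual}.

(iii) Suppose $K_1K_2K_3>Q/H$. Then $K_1\ge Q^{0.32}/H\ge Q^{1/4}$. If $K_3K_4K_5\ge QH$, then $\rho\le H^{-1/2}$, and the box is good by the second part of Proposition \ref{prop:recip}. Otherwise
\begin{equation*}
\frac{K_5}{K_1}\le\frac{K_3K_4K_5}{K_1K_2K_3}\le H^2,
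\end{equation*}
so every $K_j$ is within a factor $H^3$ of $Q^{1/3}$.

Thus all but $O((\log\log Q)^5)$ boxes are good. By Lemma \ref{lem:critical}, the remaining boxes contribute $O((\log Q)^{9/4+\varepsilon})$ to $\sum_{\bN}(\cS-\cR)$ for every $q$. By Markov's inequality, the good boxes contribute at most $1$ for all but $O(Q(\log Q)^{-A})$ primes. The theorem follows from \eqref{eq:decomp} and Lemma \ref{lem:assemble}.
\end{proof}

\section{A bilinear form in hyper-Kloosterman sums}\label{sec:bilinear}
\subsection{Initial reductions}
Define $\cK(x)=\E\,\chi(-1)\tau(\chi)^3q^{-3/2}\chibar(x)$. Apply \eqref{eq:poisson} to all five factors, and multiply the dual variables within each of the two groups. We obtain
\begin{equation*}
\cS(\bN)=\sum_{m,n\ne0}\alpha_m\beta_n\cK(mn).
\end{equation*}
By \eqref{eq:gamma}, for some $1\le X_1\le Q/H$ and $1\le X_2\le Q^{9/10}$,
\begin{equation}\label{eq:flat}
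\alpha_m\ll\frac{d_4(|m|)}{X_1^{1/2}}\Big(1+\frac{|m|}{X_1}\Big)^{-10},\qquad
\beta_n\ll\frac{d_4(|n|)}{X_2^{1/2}}\Big(1+\frac{|n|}{X_2}\Big)^{-10}.
\end{equation}
In particular $\|\alpha\|^2,\|\beta\|^2\ll(\log Q)^{15}$.

For $a\in\F_q^\times$, consider the matrix $(\cK(amn))$ indexed by $\F_q^\times$. It sends each $\chi\ne\chi_0$ to a unimodular multiple of $\chibar$, and it kills the constants. So it has norm one, and the matrix
\begin{equation*}
\kappa(m,n)=\cK(amn)+\frac1{q-1}
\end{equation*}
is unitary.

For $X\ge X_1$, the part of $\alpha$ with $X<|m|\le2X$ has norm $O((X/X_1)^{-8}(\log Q)^8)$ after reduction modulo $q$. The same holds for $\beta$, with $X_2$ in place of $X_1$. We discard $|m|>X_1H^{1/2}$ and $|n|>X_2H^{1/2}$ at a cost $O(H^{-1}(\log Q)^{16})$. We may therefore assume that
\begin{equation}\label{eq:support}
|m|\le QH^{-1/2},\qquad|n|\le Q^{0.91}
\end{equation}
on the supports of $\alpha$ and $\beta$. Let $\mathcal B$ denote the truncated form.

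\subsection{Traces of words}
For $h\in\F_q$, let $U(h)$ be the diagonal matrix with entries $e(hm/q)$, $m\in\F_q^\times$. Let $V(h)=\kappa^*U(h)\kappa$. Together $U$ and $V$ define a unitary representation of the free product $\F_q*\F_q$ of two copies of the additive group.

\begin{lemma}\label{lem:word}
In this representation, a word of length at most $\ell$ which is not the identity of $\F_q*\F_q$ has trace $O_\ell(1)$, uniformly in $a$.
\end{lemma}
\begin{proof}
After conjugation, the word is either one nontrivial letter, which has trace $-1$, or
\begin{equation*}
U(h_1)V(h_2)\cdots U(h_{n-1})V(h_n),
\end{equation*}
with $n\le\ell$ even and all $h_i\ne0$. By \eqref{eq:orth}, $\kappa$ differs from the matrix with entries
\begin{equation*}
q^{-3/2}\sum_{u,v\in\F_q^\times}e\Big(\frac{u+v-amn\,\overline{uv}}q\Big)
\end{equation*}
by a matrix of rank one and norm at most $2$. Up to $O_\ell(1)$, the trace is thus $q^{-3n/2}$ times the sum over $(\F_q^\times)^{3n}$ of $e(f/q)$, where
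\begin{equation*}
f=\sum_{i\bmod n}\big(h_im_i+(-1)^i(u_i+v_i-aw_i)\big),\qquad w_i=\frac{m_im_{i+1}}{u_iv_i}.
\end{equation*}
The polytope $\Delta$ has dimension $3n$ and depends only on $n$. By \eqref{eq:AS} it is enough to show that $f$ is nondegenerate.

Identify each monomial with its exponent. A face not containing the origin is given by $\phi=1$, where $\phi$ is a linear form which is at most $1$ on every monomial of $f$. All the $m_i$ occur in $f$, because $h_i\ne0$. Hence
\begin{equation*}
\phi(u_i)+\phi(v_i)+\phi(w_i)=\phi(m_i)+\phi(m_{i+1})\le2 ,
\end{equation*}
and for each $i$ the face omits one of $u_i,v_i,w_i$. In any linear relation modulo $q$ among the exponents, these three have equal coefficients, as the $u_i$ and $v_i$ coordinates show. A relation on the face can therefore involve only the $m_i$, and so it is trivial. A common zero of the $x\,\partial f_\sigma/\partial x$ in the torus would give a relation with all coefficients nonzero. This proves nondegeneracy.
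\end{proof}

Put $H_1=\lfloor H^{1/4}\rfloor$ and $H_2=\lfloor Q^{1/20}\rfloor$. For $j=1,2$ define
\begin{equation*}
D_j=\sum_{|h|<H_j}p_j(h)U(h),\qquad p_j(h)=\frac{H_j-|h|}{H_j^2}.
\end{equation*}
Each $p_j$ is a probability distribution with $p_j(h)\le1/H_j$. The entries of the diagonal matrix $D_j$ are values of a Fej\'er kernel. They are nonnegative, and they are at least $1/4$ for $|m|\le q/(2H_j)$. Define the Hermitian matrix
\begin{equation*}
T=\kappa^*D_1\kappa-H_1^{-1}I=\sum_{h\ne0}p_1(h)V(h).
\end{equation*}
Removing $h=0$ lets us use a trace of bounded length, although $H_1$ is only a power of $\log Q$.

\begin{lemma}\label{lem:trace}
We have $\tr\big((D_2T)^{40}\big)\ll1$.
\end{lemma}
\begin{proof}
The trace is a combination of traces of words
\begin{equation*}
U(g_1)V(h_1)\cdots U(g_{40})V(h_{40})\qquad(h_i\ne0),
\end{equation*}
with weights $\prod_ip_2(g_i)p_1(h_i)$. Nontrivial words contribute $O(1)$ by Lemma \ref{lem:word}.

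Put $\sigma_i=g_1+\dots+g_i$. If a word is trivial, so is its image in the wreath product $\F_q\wr\F_q$. This means that $\sum_{\sigma_i=\sigma}h_i=0$ for each $\sigma\in\F_q$. Since $h_i\ne0$, no value occurs exactly once among the $\sigma_i$. So at least twenty of the $\sigma_i$ repeat an earlier value. Given $g_1,\dots,g_{i-1}$, a repetition at $i$ has probability at most $40/H_2$. The trivial words thus have total weight $O(H_2^{-20})=O(Q^{-1})$, and each has trace $q-1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dual}}
Let $z=(\log Q)/100$, and let $\Pi$ be the product of the primes in $(z,2z]$. Then $\Pi\le4^{2z}\le Q^{0.03}$. Let $\mathcal D$ be the set of divisors of $\Pi$ with exactly $r$ prime factors, so that $|\mathcal D|\gg(\log Q)^{r-1}$. For $d\in\mathcal D$ define vectors on $\F_q^\times$ by
\begin{equation*}
\alpha^{(d)}(dm)=\alpha_m,\qquad\beta^{(d)}(n\Pi/d)=\beta_n,
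\end{equation*}
and zero elsewhere. By \eqref{eq:support}, they are supported in $|m|\le q/(2H_1)$ and $|n|\le q/(2H_2)$ respectively.

Take $a=\overline\Pi$ in the definition of $\kappa$. By \eqref{eq:flat}, the term $1/(q-1)$ in $\kappa$ contributes $O(Q^{-1/21})$. So for every $d$,
\begin{equation*}
\mathcal B=\sum_m\alpha^{(d)}(m)\,(\kappa\beta^{(d)})(m)+O(Q^{-1/21}).
\end{equation*}
Cauchy's inequality and the lower bound for $D_1$ give
\begin{equation}\label{eq:cauchy}
|\mathcal B|^2\ll\|\alpha\|^2\Big(\frac{\|\beta\|^2}{H_1}+|\langle T\beta^{(d)},\beta^{(d)}\rangle|\Big)+Q^{-2/21}.
\end{equation}

The vectors $\beta^{(d)}$ are almost orthogonal. Let $g=(d,d')$, and suppose $d/g$ has $j$ prime factors. By \eqref{eq:flat} and Cauchy's inequality,
\begin{equation*}
|\langle\beta^{(d)},\beta^{(d')}\rangle|\le\sum_{n\ne0}|\beta_{nd/g}\beta_{nd'/g}|\ll z^{-j}(\log Q)^{15}.
\end{equation*}
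Given $d$ and $j$, there are $O(z^j)$ choices of $d'$. So the matrix $F$ with columns $\beta^{(d)}$ has $\|F\|^2\ll(\log Q)^{15}$. By the support condition, $F=D_2^{1/2}F'$ with $\|F'\|\le2\|F\|$.

The $\ell^{40}$ norm of the diagonal of a matrix is at most its Schatten norm of order $40$. We apply this to $F^*TF=F'^*(D_2^{1/2}TD_2^{1/2})F'$ and use Lemma \ref{lem:trace}. The result is
\begin{equation*}
\Big(\sum_{d\in\mathcal D}|\langle T\beta^{(d)},\beta^{(d)}\rangle|^{40}\Big)^{1/40}
\le\|F'\|^2\big(\tr (D_2T)^{40}\big)^{1/40}\ll(\log Q)^{15}.
\end{equation*}
Hence some $d$ has $\langle T\beta^{(d)},\beta^{(d)}\rangle\ll(\log Q)^{15-(r-1)/40}$. With this $d$, \eqref{eq:cauchy} gives $\mathcal B\ll(\log Q)^{16-r/80}$. \qed

\section{Reciprocity}\label{sec:recip}
We begin the proof of Proposition \ref{prop:recip}. Let $N_1\ge Q^{1/10}$ and put $K=Q/N_1$, so that $Q^{-\eta}\le K\le Q^{9/10}$. Write
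\begin{equation*}
b_l=l^{-1/2}\sum_{n_2n_3n_4n_5=l}\ \prod_{j=2}^5W(n_j/N_j).
\end{equation*}
This sequence is nonnegative and supported in $[\Lambda/16,16\Lambda]$.

Apply \eqref{eq:poisson} to $S_{N_1}$ only. Since $\epsilon(\chi)^{-2}\tau(\chi)=\tau(\chibar)$, formula \eqref{eq:orth} gives
\begin{equation*}
\cS(\bN)=\frac{\sqrt{N_1}}q\sum_{q\nmid kl}W^\dagger\Big(\frac{kN_1}q\Big)b_l\Big(e\Big(\frac{l\overline k}q\Big)+\frac1{q-1}\Big).
\end{equation*}
The terms with $|k|\ge Q$ are negligible. We also have
\begin{equation*}
\sum_{k\ne0}|W^\dagger(kN_1/q)|\ll K,\qquad\sum_lb_l\ll\Lambda^{1/2},\qquad\sum_{q\mid l}b_l\ll\Lambda^{1/2}/q .
\end{equation*}
So we may drop the term $1/(q-1)$ and the condition $q\nmid l$ at a cost $O(\rho)$. The terms $k$ and $-k$ are complex conjugates. For $1\le k<Q$, reciprocity and orthogonality modulo $k$ give
\begin{equation}\label{eq:recip}
e\Big(\frac{l\overline k}q\Big)=e\Big(\frac l{kq}\Big)e\Big(-\frac{l\overline q}k\Big)
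=e\Big(\frac l{kq}\Big)\frac1{\varphi(k)}\sum_{\psi\ (k)}\psi(-q)\sum_{x\ (k)}\psi(x)e\Big(\frac{xl}k\Big).
\end{equation}
Accordingly
\begin{equation}\label{eq:split}
\cS(\bN)=\cS^0+2\re\cS^*+O(\rho+Q^{-1}).
\end{equation}
Here $\cS^*$ is the contribution of the nonprincipal $\psi$ with $1\le k<Q$. With $c_k(l)$ the Ramanujan sum, the principal characters give
\begin{equation*}
\cS^0=\frac{\sqrt{N_1}}q\sum_\pm\sum_{k,l\ge1}W^\dagger\Big(\pm\frac{kN_1}q\Big)b_l\frac{c_k(l)}{\varphi(k)}e\Big(\pm\frac l{kq}\Big).
\end{equation*}
Proposition \ref{prop:recip} follows from \eqref{eq:split} and Lemmas \ref{lem:principal} and \ref{lem:nonprincipal} below.

\section{The main terms}\label{sec:main}
\begin{lemma}\label{lem:principal}
On GRH,
\begin{equation*}
\frac1Q\sum_q|\cS^0-\cR(\bN)|\ll Q^\varepsilon\big(Q^{-1/50}+\rho K^{-1/2}\big).
\end{equation*}
\end{lemma}
\begin{proof}
Let $Y=Q+16\Lambda/Q$, so that $l/(kq)\le Y$ in $\cS^0$. Fix a smooth compactly supported function $\omega$ on $[0,\infty)$ which equals $1$ on $[0,1]$. For $\re z>0$ put
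\begin{equation*}
\Phi_\pm(z)=\int_0^\infty e(\pm x)\,\omega(x/Y)\,x^{z-1}dx .
\end{equation*}
Integration by parts shows that for fixed $0<\re z<1$,
\begin{equation}\label{eq:Phi1}
\Phi_\pm(z)=\Gamma(z)(2\pi)^{-z}e^{\pm i\pi z/2}+O\big((1+|z|)^BY^{1-B}\big).
\end{equation}
Plancherel's formula, applied to $e(\pm x)\omega(x/Y)$ and its derivatives, gives
\begin{equation}\label{eq:Phi2}
\int|\Phi_\pm(\varepsilon+it)|^2(1+|t|/Y)^B\,dt\ll Y^{2\varepsilon}.
\end{equation}

Write $u_j=\half-s_j$. For $y>0$ we have
\begin{equation*}
W^\dagger(\pm y)=\frac1{2\pi i}\int_{(-\varepsilon)}\widetilde W(s_1)\Gamma(u_1)(2\pi y)^{-u_1}e^{\mp i\pi u_1/2}\,ds_1 .
\end{equation*}
Mellin inversion in the other weights now gives
\begin{multline}\label{eq:S0}
\cS^0=\frac1{(2\pi i)^6}\iint\prod_{j=1}^5\widetilde W(s_j)N_j^{s_j}\cdot q^{z-s_1-1/2}\,\frac{\Gamma(u_1)}{(2\pi)^{u_1}}\\
\times\sum_\pm e^{\mp i\pi u_1/2}\Phi_\pm(z)\,D(s,z)\,dz\,ds .
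\end{multline}
The contours are $\re z=\half$, $\re s_1=-\varepsilon$, and $\re s_j=j\varepsilon$ for $j\ge2$. With $w=u_1-z$ and $v_j=\half+s_j+z$,
\begin{equation*}
D(s,z)=\sum_{k,n_2,\dots,n_5\ge1}\frac{c_k(n_2n_3n_4n_5)}{\varphi(k)\,k^w\,n_2^{v_2}\cdots n_5^{v_5}} .
\end{equation*}
This series converges absolutely on the contours.

The ratio $c_{p^i}(p^j)/\varphi(p^i)$ equals $1$ for $i\le j$, equals $-1/(p-1)$ for $i=j+1$, and vanishes otherwise. Put $y=p^{-w}$ and $E(x)=\prod_{j=2}^5(1-xp^{-v_j})^{-1}$. The Euler factor of $D$ at $p$ is then
\begin{equation*}
D_p=\frac{E(1)-yE(y)}{1-y}-\frac{yE(y)}{p-1}.
\end{equation*}
For $\varepsilon\le\re z\le\half$ we have $\re w\ge\varepsilon$ and $\re(v_j+w)\ge1+\varepsilon$. The terms with $p\mid k$ are therefore $O(p^{-1-\varepsilon})$. So in this strip $D$ equals $\prod_{j\ge2}\zeta(v_j)$ times a bounded holomorphic Euler product.

Move $z$ to $\re z=\varepsilon$. We cross four simple poles, at $z=u_j$ for $2\le j\le5$. At $z=u_2$ we have $v_2=1$, $y=p^{s_1-s_2}$ and $v_j=1+s_j-s_2$. Let $E_1(x)=\prod_{j=3}^5(1-xp^{-v_j})^{-1}$, so that $E(x)=E_1(x)/(1-x/p)$. Since
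\begin{equation*}
\frac1{1-y}+\frac1{p-1}=\frac{p-y}{(1-y)(p-1)},
\end{equation*}
we find
\begin{equation*}
\Big(1-\frac1p\Big)D_p=\frac{E_1(1)-yE_1(y)}{1-y}.
\end{equation*}
The right side is the Euler factor of $Z_{\{1,2\}}(s)$. Hence the residue of $D$ is $Z_{\{1,2\}}(s)$. By \eqref{eq:Phi1}, up to a negligible error,
\begin{equation*}
\frac{\Gamma(u_1)}{(2\pi)^{u_1}}\sum_\pm e^{\mp i\pi u_1/2}\Phi_\pm(u_2)=G(s_1,s_2),
\end{equation*}
and the power of $q$ is $q^{-s_1-s_2}$. The other poles are treated in the same way. So the four residues give the part of $\cR(\bN)$ which comes from the $R_I$ with $1\in I$.

In each of the six integrals with $1\notin I$, move $s_1$ to $\re s_1=-1/5$. No pole is crossed. Each of these integrals is therefore $O(Q^\varepsilon N_1^{-1/5})=O(Q^{-1/50+\varepsilon})$.

It remains to bound \eqref{eq:S0} on the line $z=\varepsilon+it$. There $D\ll(1+|t|+|s|)^\varepsilon$ by the Lindel\"of bound. Multiply by any $a_q$ with $|a_q|\le1$ and sum over $q$. For fixed $s$, apply Cauchy's inequality in $t$, together with \eqref{eq:Phi2} and the case $C=1$, $T=Y$ of \eqref{eq:LS}. The total is
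\begin{equation*}
\ll Q^\varepsilon Y^{1/2}\ll Q^\varepsilon\big(Q^{1/2}+\rho QK^{-1/2}\big).\qedhere
\end{equation*}
\end{proof}

\section{Assembling the main terms}\label{sec:assemble}
We prove Lemma \ref{lem:assemble}. To get \eqref{eq:Rsmall}, take all $\re s_j=1/5$, or all $\re s_j=-1/5$, and use \eqref{eq:Rbound}.

The definition of $\cR(\bN)$ makes sense for all $N_j=2^{\nu_j}$ with $\nu_j$ real, and it gives a Schwartz function of $\nu$. The partition of unity implies that $\widetilde W(0)=\log2$, and that $\widetilde W(2\pi im/\log2)=0$ for integers $m\ne0$. By Poisson summation,
\begin{equation*}
\sum_{\nu\in\Z^5}\cR(2^{\nu_1},\dots,2^{\nu_5})=R(0)=P(\log q).
\end{equation*}

We must remove the tuples which are not boxes. From \eqref{eq:Rbound},
\begin{equation*}
\cR(\bN)\ll Q\prod_j\min(N_j,1/N_j)^{1/5}.
\end{equation*}
So the tuples with some $N_j\notin[Q^{-20},Q^{20}]$ contribute $O(Q^{-1})$, and only $O((\log Q)^5)$ tuples remain.

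If $N_j>Q^{1+\eta}$, take $\re s_j=-1/5$ and the other real parts zero. This gives $\cR(\bN)\ll Q^{-\eta/5+\varepsilon}$.

If $N_j\le1/2$, take $\re s_j=1/5$ and the other real parts distinct and of size $O(\varepsilon)$. The terms $R_I$ with $j\in I$ contribute $O(Q^{-1/5+\varepsilon})$. For $j\notin I$, the function $R_I$ is an absolutely convergent Dirichlet series $\sum_{n\ge1}c(n)n^{-s_j}$ in the variable $s_j$. The integral over $s_j$ is then $\sum_nc(n)W(n/N_j)=0$. This proves the lemma. \qed

\section{Treating the error terms}\label{sec:error}
\subsection{The nonprincipal characters}
\begin{lemma}\label{lem:nonprincipal}
On GRH, $Q^{-1}\sum_q|\cS^*|\ll Q^{-1/10+\varepsilon}+\rho Q^\varepsilon$. If $K\ge Q^{1/4}$, the last term may be replaced by $\rho(\log Q)^{10}$.
\end{lemma}
\begin{proof}
It suffices to bound $\sum_qa_q\cS^*$ for $|a_q|\le1$. Suppose a character modulo $k=cd$ is induced by the primitive character $\psi$ modulo $c>1$. By M\"obius inversion, its Gauss sum in \eqref{eq:recip} is
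\begin{equation*}
\tau(\psi)\sum_{f\mid(d,l)}f\,\mu(d/f)\psi(d/f)\overline\psi(l/f).
\end{equation*}
Fix $d<Q$ and $f\mid d$, and restrict to $C<c\le2C$, where $C$ is a power of two. Put
\begin{equation*}
u=\frac{Cd}K,\qquad X=\frac\Lambda{CdQ},\qquad T=1+X .
\end{equation*}

We first separate the variables. We have $kN_1/q\asymp u$. On this range $W^\dagger(kN_1/q)$ is an integral of powers $(k/q)^{iv}$ against a measure of total mass $O((1+u)^{-B})$. We absorb $q^{-iv}Q/q$ into $a_q$. Next, $x=l/(kq)$ lies in $[X/64,16X]$. Inserting a smooth cutoff and using Plancherel's formula, we may write there
\begin{equation*}
e(x)=\int\Phi(t)x^{-it}dt,\qquad\int|\Phi(t)|^2(1+|t|/T)^Bdt\ll1 .
\end{equation*}
Let $B_f(t,\psi)=\sum_lb_{fl}\overline\psi(l)l^{-it}$. Since $\varphi(k)\gg k/\log Q$, the contribution of $(C,d,f)$ is
\begin{equation}\label{eq:Cdf}
\ll\frac{\sqrt{N_1}}Q\,\frac{f\log Q}{d\sqrt C\,(1+u)^B}\sum_{C<c\le2C}\sumstar_{\psi\ (c)}\int|\Phi(t)|\,\Big|\sum_qa_q\psi(q)q^{it}\Big|\,|B_f(t,\psi)|\,dt,
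\end{equation}
for some $|a_q|\le1$.

To bound $B_f$, apply Mellin inversion to its four weights. The resulting Dirichlet series in $l$ is a product of four L-functions of $\overline\psi$, times a finite Euler product over $p\mid f$. On the critical line the latter is $O(f^\varepsilon)$. There are no poles, because $\psi$ is nonprincipal. Hence
\begin{equation*}
|B_f(t,\psi)|^2\ll f^{-1+\varepsilon}\int_{\mathbb R^4}\prod_{j=2}^5|\widetilde W(iy_j)|\,|L(\half+it+iy_j,\overline\psi)|^2\,dy .
\end{equation*}
Note that $T\le Q^4$. It follows that
\begin{equation}\label{eq:Bmean}
\sumstar_{\psi\ (c)}|B_f(t,\psi)|^2\ll f^{-1+\varepsilon}c\,\cL^2(1+|t|/T).
\end{equation}
Here $\cL=Q^\varepsilon$ is always admissible, by the Lindel\"of bound. If $C\ge Q^{1/8}$, we may take $\cL=(\log Q)^9$. For this we use Lemma \ref{lem:szabo} with $n=8$ at heights up to $c^{100}$, and the Lindel\"of bound above that height.

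Apply Cauchy's inequality to \eqref{eq:Cdf}, insert \eqref{eq:LS} and \eqref{eq:Bmean}, and sum over $f\mid d$. The contribution of $(C,d)$ is
\begin{align*}
&\ll\frac{d^\varepsilon\cL\log Q}{(1+u)^B}\Big(\frac C{dK}\Big)^{1/2}\big(CT^{1/2}+Q^{1/2}\big)\\
&\ll\frac{d^\varepsilon\cL\log Q}{(1+u)^B}\Big(\frac{Ku^{3/2}}{d^2}+\frac{Q^{1/2}u^{1/2}}d+\frac{\rho Qu}{d^2}\Big).
\end{align*}
In the second line we used $(\Lambda/KQ)^{1/2}=\rho Q/K$. Now sum over $C$ and $d$. The first two terms give $O(Q^{9/10+\varepsilon})$, and the third gives $O(\rho Q^{1+\varepsilon})$.

Finally let $K\ge Q^{1/4}$, and consider the third term again. The range $C\ge Q^{1/8}$ gives $O(\rho Q(\log Q)^{10})$. For $C<Q^{1/8}$ we have $u/d^2\le Q^{-1/8}/d$, so this range gives $O(\rho Q^{7/8+\varepsilon})$.
\end{proof}

\subsection{The critical boxes}\label{sec:critical}
We prove Lemma \ref{lem:critical}. For $\chi\ne\chi_0$,
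\begin{equation*}
S_N(\chi)\ll\int|\widetilde W(it)|\,|L(\half+it,\chi)|\,dt,
\end{equation*}
and the range $|t|>q$ is negligible. We apply Lemma \ref{lem:szabo} with $n=5$, and we use
\begin{equation*}
\big(1+\min(\log q,1/x)\big)^{1/2}\ll(\log q)^{1/10+\varepsilon}(1+1/x)^{2/5-\varepsilon}
\end{equation*}
for each of the ten pairs. This gives
\begin{equation*}
\cS(\bN)\ll(\log q)^{9/4+11\varepsilon}\int_{\mathbb R^5}\prod_j|\widetilde W(it_j)|\prod_{i<j}\Big(1+\frac1{|t_i-t_j|}\Big)^{2/5-\varepsilon}dt .
\end{equation*}
By Selberg's integral, $\prod_{i<j\le5}|t_i-t_j|^{-\theta}$ is locally integrable for $\theta<2/5$. By homogeneity, its integral over a cube centered at the origin grows polynomially with the side. Since $\widetilde W$ decays rapidly, the last integral converges. This proves Lemma \ref{lem:critical}, and with it Theorem \ref{thm:main}. \qed

\end{document}
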